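# Global solutions of finite mass and local thermalization for the Vlasov–Poisson–Landau system in $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global smooth solutions of the two-species Vlasov–Poisson–Landau system with Coulomb collisions that describe a cloud of finite mass expanding into vacuum. The data need not be close to a Maxwellian, and they may be arbitrarily close to the vacuum. However small the mass, the solution approaches a local Maxwellian. Friction between the species replaces the opposite logarithmic drifts of the collisionless theory by one common drift.

## 1. Introduction

We study a plasma of two species with equal masses and opposite charges:
$$
\partial_tF_\pm+v\cdot\nabla_xF_\pm\mp\nabla_x\phi\cdot\nabla_vF_\pm=Q(F_++F_-,F_\pm),\qquad -\Delta_x\phi=\int(F_+-F_-)\,dv. \tag{1.1}
$$
Here $F_\pm\ge0$, $x,v\in\mathbb R^3$, and $Q$ is the Landau operator for the Coulomb interaction,
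$$
Q(g,f)=\nabla\cdot\big(a[g]\nabla f-b[g]f\big),\quad a[g]=\Phi*g,\quad b[g]=\nabla\cdot a[g],\quad \Phi(v)=\frac1{|v|}\Big(I-\frac{v\otimes v}{|v|^2}\Big).
$$
We look for solutions of finite mass and energy. To follow the expansion, fix $0<\delta\le1$ and $t_0\ge1$, and write
$$
F_\pm(t,x,v)=\nu(y)f_\pm(t,y,w),\qquad y=\frac xt,\quad w=tv-x,\quad \nu(y)=\delta\langle y\rangle^{-6}.
$$
For a pair $g=(g_+,g_-)$ let $g_1=g_++g_-$ and $\mathcal Q(g,f)_\pm=Q(g_1,f_\pm)$. With $\ell=\nabla\log\nu$, the system (1.1) becomes
$$
Df=\nu\mathcal Q(f,f),\qquad D=\partial_t+t^{-2}w\cdot(\nabla_y+\ell)\pm t^{-1}E\cdot\nabla_w,\qquad f(t_0)=f_0, \tag{1.2}
$$
where $E=-\nabla(-\Delta)^{-1}(\nu\varrho)$ and $\varrho=\int(f_+-f_-)\,dw$. The physical field is $t^{-2}E(t,x/t)$.

Define $U=(\rho_+,\rho_-,u,T)$ by
$$
\rho_\pm=\int f_\pm\,dw,\quad \rho=\rho_++\rho_-,\quad \rho u=\int wf_1\,dw,\quad 3\rho T=\int|w-u|^2f_1\,dw.
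$$
The local Maxwellian and the microscopic part are
$$
M_\pm=\rho_\pm(2\pi T)^{-3/2}e^{-|w-u|^2/2T},\qquad G=f-M.
$$
A subscript $0$ on these quantities refers to $f_0$.

**Notation.** We put $\xi=w-u$ and $\theta(t,y)=1+\nu(y)(t-t_0)\le t$. The norms in the velocity variable are
$$
|p|_\sigma^2=\int\langle\xi\rangle^{-3}\big(|\nabla p|^2+|\xi\times\nabla p|^2\big)+\langle\xi\rangle^{-1}p^2\,dw,\qquad |g|_*=|\langle\xi\rangle^{10}g|_2,
$$
$$
|g|_\beta=|e^{\beta|\xi|^2}g|_2,\quad |g|_{\beta,\sigma}=|e^{\beta|\xi|^2}g|_\sigma,\quad |g|_M=|M^{-1/2}g|_2,\quad |g|_{M,\sigma}=|M^{-1/2}g|_\sigma .
$$
For pairs, the squares are summed over $\pm$. Double bars indicate an additional $L^2$ norm in $y$.

The unit ball with center $z$ is $B=B_z$. The cutoff $\chi=\chi_z$ is a translate of a fixed smooth function, equal to $1$ on $B$ and supported in $2B$. We write $\|\cdot\|_{H^k_{ul}}=\sup_z\|\cdot\|_{H^k(B_z)}$. Unless stated otherwise, $\partial^\alpha$ is a derivative in $y$.

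We assume that $f_0\ge0$ is smooth and that
$$
|\partial^\alpha_{y,w}f_0|\le C_\alpha e^{-\beta_*|w|^2}\ \text{ for all }\alpha,\qquad \rho_{0,\pm}\ge c_0>0,\qquad \int\nu\varrho_0\,dy=0, \tag{1.3}
$$
$$
T_1\le T_0(y)\le T_2,\qquad T_2<2T_1,\qquad \beta_*>\frac1{4T_1}. \tag{1.4}
$$
Decreasing $\beta_*$, we may suppose $\beta_*<1/(2T_2)$. Let $\mathcal S$ be the space of smooth $f$ such that $e^{\beta|w|^2}\partial^\alpha_{y,w}f$ is bounded for all $\alpha$ and all $\beta<\beta_*$.

**Theorem 1.1.** *Assume (1.3)–(1.4). There is $\varepsilon_0>0$, depending only on $c_0,T_1,T_2,\beta_*$ and finitely many $C_\alpha$, with the following property. If*
$$
\varepsilon:=t_0^{-1}+\sqrt\delta\,\|\varrho_0\|_{H^3_{ul}}\le\varepsilon_0,
$$
*then (1.2) has a unique nonnegative solution $f\in C([t_0,\infty);\mathcal S)$. The corresponding solution of (1.1) has finite mass and energy. Uniformly in $t$, $y$ and $\delta$,*
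$$
\rho_\pm\sim1,\qquad T\sim1,\qquad |E|\lesssim\sqrt\nu,\qquad |G(t,y)|_M\lesssim\theta(t,y)^{-1/5}. \tag{1.5}
$$

The shape of $f_0$ is not assumed to be near a Maxwellian. For instance, $f_{0,+}$ and $f_{0,-}$ can be any two nonzero, nonnegative functions in $C_c^\infty(\mathbb R^3_w)$ with the same integral. A large $t_0$ means that the expansion is fast compared with the thermal speed. For small $\delta$ the charge $\varrho_0$ need not be small.

The global theory of (1.1) has been developed at positive density. Guo [13] treated perturbations of a Maxwellian in a periodic box. Strain and Zhu [21] and Wang [22] treated the whole space, where the solutions have infinite mass.

Near vacuum, global solutions are known for the Vlasov–Poisson system [2] and for a Vlasov–Poisson–Boltzmann system [11]. For the Landau equation with kernel of order $|v|^{\gamma+2}$, the vacuum is stable when $-2<\gamma<0$ by Luk [19], and for hard potentials by Chaturvedi [6]. For the cutoff Boltzmann equation near traveling Maxwellians, see [3].

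These results use dispersion to make the collisions integrable in time. In the variables of (1.2) the collision term carries the factor $t^{-\gamma-3}$, which is integrable only for $\gamma>-2$. For the Coulomb kernel $\gamma=-3$ it does not decay at all, and this case was left open in [19]. Apart from explicit solutions such as traveling Maxwellians, we know of no earlier global smooth solutions of finite mass for (1.1) in $\mathbb R^3$, even without the field.

The field adds a second difficulty, because $t^{-1}E$ is not integrable either. The moment equations are
$$
\partial_tU=t^{-1}\Big(0,\,0,\,\frac{\varrho E}{\rho},\,\frac{2E\cdot J}{3\rho}\Big)+t^{-2}\mathcal R,\qquad J=\int\xi(f_+-f_-)\,dw, \tag{1.6}
$$
where $\mathcal R$ comes from the transport term. The charge is essentially frozen, so $E$ does not tend to zero. If the current $J$ did not decay, the Joule term would drive $T$ out of every range in which Gaussian weights can be used.

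We resolve this with the idea of Wang [22]. He observed that the linearized collision operator decouples on the sum and the difference of the species, and that its kernel on the difference contains neither momentum nor energy. One can therefore close the estimates with the decay of the difference, without needing decay of the whole solution.

In [22] this gives fast decay of the field. Here it gives decay of the current. Since the densities are unequal, we use the weighted difference
$$
f_2=f_+-f_--\frac\varrho\rho f_1 .
$$
Collisions act on it by the linear homogeneous law $\partial_tf_2=\nu Q(f_1,f_2)$. It has zero mass and carries all of $J$. Its decay makes the Joule term integrable, although $U$ does not decay.

The proof also uses several known devices:

- the decomposition around the local Maxwellian of Liu, Yang and Yu [18];
- two different Gaussian weights, as in Caflisch [4] and Guo, Jang and Jiang [14];
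- a weight decreasing in time, as in Duan, Yang and Zhao [8];
- a two-tier energy with a growing top order, as in Guo and Tice [15];
- an initial comparison with the homogeneous equation, in the spirit of [1].

The last step is possible for large profiles because of the theorem of Guillen and Silvestre [10].

Our second theorem identifies the final state.

**Theorem 1.2.** *For the solution of Theorem 1.1 there are bounded functions $\rho_\pm^\infty,u^\infty,T^\infty,E^\infty$ of $y$ such that, with $\rho^\infty=\rho^\infty_++\rho^\infty_-$ and $\varrho^\infty=\rho^\infty_+-\rho^\infty_-$,*
$$
|\rho_\pm-\rho_\pm^\infty|+|E-E^\infty|+\Big|u-u^\infty-\frac{\varrho^\infty E^\infty}{\rho^\infty}\log\frac t{t_0}\Big|\lesssim t^{-1/2},\qquad |T-T^\infty|\lesssim\theta^{-1/5}.
$$
*Moreover, $|\rho_\pm^\infty-\rho_{0,\pm}|+|u^\infty-u_0|+|T^\infty-T_0|\lesssim\varepsilon^{1/8}$.*

**Remark 1.3.** If $f_{0,+}=f_{0,-}$, then $E=0$ and $F_++F_-$ solves the Landau–Coulomb equation. The final profile is Gaussian in $w$ for every $y$. Hence, if $f_0$ is not Maxwellian, $f$ moves away from $f_0$ by an amount that does not vanish as $\delta\to0$. Free transport therefore does not approximate these small solutions for all time, in contrast with [19].

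**Remark 1.4.** Without collisions, modified scattering shifts the two species by $\pm E^\infty\log t$ in the variable $w$; see [7, 17]. Here both are shifted by $(\varrho^\infty/\rho^\infty)E^\infty\log t$.

**Remark 1.5.** We do not prove stability of the vacuum for all small data. We need a lower bound on the density by the profile $\nu$, a large $t_0$, and the restrictions (1.4). The exponent $1/5$ is not meant to be optimal.

Section 2 collects the estimates for the collisions and the field. Section 3 contains the local theory and the energy estimates. Section 4 proves the decay of $G$ and Theorem 1.1, and Section 5 proves Theorem 1.2.

## 2. Preliminary

In the first lemma we translate so that $u=0$.

**Lemma 2.1.** *Let $\beta$ range over a compact subset of $(0,\infty)$, and put $m=e^{\beta|w|^2}$. Then*
$$
|\langle Q(g,f),m^2h\rangle|\lesssim|g|_*|f|_{\beta,\sigma}|h|_{\beta,\sigma}. \tag{2.1}
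$$
*If $g$ is a centered Maxwellian with density and temperature $T$ in compact subsets of $(0,\infty)$, and $\beta$ stays below $1/(2T)$ by a fixed amount, then for some $R$*
$$
\langle Q(g,f),m^2f\rangle\le-c|f|_{\beta,\sigma}^2+C\int_{|w|\le R}f^2 . \tag{2.2}
$$
*If $g\ge0$, $\int g\ge c_1$ and $|g|_*\le C_1$, then, with constants depending on $c_1$ and $C_1$,*
$$
\langle Q(g,f),m^2f\rangle\le-c|f|_{\beta,\sigma}^2+C|f|_\beta^2 . \tag{2.3}
$$

*Proof.* With $p=mf$ and $p'=mh$,
$$
\langle Q(g,f),m^2h\rangle=-\int a(\nabla p-2\beta wp)\cdot(\nabla p'+2\beta wp')+\int p\,b\cdot(\nabla p'+2\beta wp').
$$
We have $\Phi(w-w_*)e\cdot e=|(w-w_*)\times e|^2/|w-w_*|^3$. Splitting the convolution at $|w_*|=|w|/2$ gives
$$
a[|g|]e\cdot e\lesssim|g|_*\langle w\rangle^{-3}(|e|^2+|w\times e|^2).
$$
Next, $\nabla\cdot\Phi=-2w/|w|^3$. Split $b=b'+b''$ according to whether $|w-w_*|\ge1$. Then $|b'|\lesssim\langle w\rangle^{-2}|g|_*$, and the Hardy–Littlewood–Sobolev inequality gives $|\langle w\rangle^{10}b''|_{L^6}\lesssim|g|_*$. Since $|\langle w\rangle^{-3/2}p|_{H^1}\lesssim|p|_\sigma$, Hölder's inequality yields (2.1).

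For $h=f$, the identity $\nabla\cdot b=-8\pi g$ gives
$$
\langle Q(g,f),m^2f\rangle=-\int a\nabla p\cdot\nabla p+\int p^2\big(4\beta^2aw\cdot w+2\beta b\cdot w+4\pi g\big). \tag{2.4}
$$
Under the hypotheses of (2.3), a fixed amount of mass lies in a fixed ball. The part of this ball where $|(w-w_*)\times e|\le\eta(|e|+|w\times e|)$ has measure $O(\eta)$. It therefore carries little mass when $\eta$ is small, by the $L^2$ bound. Consequently
$$
ae\cdot e\gtrsim\langle w\rangle^{-3}(|e|^2+|w\times e|^2).
$$
In the last integral of (2.4), the coefficients involving $a$ and $b'$ are bounded. The terms involving $b''$ and $g$ are absorbed by interpolation between $L^2$ and $H^1$. This proves (2.3).

For a Maxwellian, $b=-aw/T$. The last coefficient in (2.4) is then $2\beta(2\beta-1/T)aw\cdot w+4\pi g$, which is at most $-c\langle w\rangle^{-1}$ for large $w$. This proves (2.2). ∎

Define
$$
\Lambda g=\Big(\int g_+,\ \int g_-,\ \frac1\rho\int\xi g_1,\ \frac1{3\rho}\int(|\xi|^2-3T)g_1\Big),\qquad Pg=\partial_UM\cdot\Lambda g .
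$$
Then $P$ is the orthogonal projection, for $|\cdot|_M$, onto the tangent space to the Maxwellians. We have $\partial_tU=\Lambda\partial_tf$ and $\partial_tM=P\partial_tf$. The conservation laws give
$$
P\big(\mathcal Q(g,h)+\mathcal Q(h,g)\big)=0. \tag{2.5}
$$
This proves (1.6), with $\mathcal R=-\Lambda(w\cdot(\nabla_y+\ell)f)$. The condition $Pg=0$ says that $\int g_\pm$, $\int wg_1$ and $\int|w|^2g_1$ vanish. It is therefore satisfied by every $\partial^\alpha G$.

**Lemma 2.2.** *Let $\mathcal Lg=\mathcal Q(M,g)+\mathcal Q(g,M)$. If $\rho_\pm$ and $T$ lie in a compact subset of $(0,\infty)$, then*
$$
\langle\mathcal Lg,g\rangle_M\le-c|g-Pg|_{M,\sigma}^2 .
$$

*Proof.* Put $\eta=\varrho/\rho$ and $g_2=g_+-g_--\eta g_1$. Since $M_\pm=(1\pm\eta)M_1/2$,
$$
\sum_\pm\frac{g_\pm^2}{M_\pm}=\frac1{M_1}\Big(g_1^2+\frac{g_2^2}{1-\eta^2}\Big),\qquad (\mathcal Lg)_1=Q(M_1,g_1)+Q(g_1,M_1),\qquad (\mathcal Lg)_2=Q(M_1,g_2).
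$$
After an affine change of velocity, these are the two operators of [22]. They are coercive in the $\sigma$ norm on the orthogonal complements of $\operatorname{span}\{1,\xi,|\xi|^2\}M_1$ and $\operatorname{span}\{M_1\}$, respectively ([12, Lemma 5] and [22, Lemma 2.1]). Together the two kernels form the range of $P$. ∎

**Lemma 2.3.** *If $\int\nu\varrho=0$ and $k\ge2$, then*
$$
\|E\|_{H^{k+1}(2B_z)}\lesssim\sqrt{\delta\nu(z)}\,\|\varrho\|_{H^k_{ul}},\qquad |E(z)|\lesssim\sqrt{\delta\nu(z)}\,\|\varrho\|_{L^\infty}.
$$

*Proof.* Let $\Gamma(y)=y/(4\pi|y|^3)$. For $|z|\ge1$, neutrality gives $E(z)=\int(\Gamma(z-y)-\Gamma(z))\nu\varrho\,dy$. The region $|y|\le|z|/2$ contributes $O(\delta|z|^{-3})\|\varrho\|_\infty$. Its complement contributes $O(\delta|z|^{-5})\|\varrho\|_\infty$. The case $|z|\le1$ is immediate, and interior elliptic estimates give the first bound. ∎

The total charge $\int\nu\varrho$ is conserved, so this lemma applies at all times.

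**Lemma 2.4.** *For $s>0$,*
$$
\int_{t_0}^t\frac{\sqrt\nu}{t'}\theta^s\,dt'\lesssim\theta(t)^s,\qquad \int_{t_0}^t\frac{\sqrt\nu}{t'}\,dt'\lesssim\log(e\theta(t)),\qquad \int_t^\infty\frac{\sqrt\nu}{t'}\theta^{-s}\,dt'\lesssim\theta(t)^{-s}.
$$
*For $0\le s<1$, $\int_{t_0}^\infty t^{-2}\theta^s\,dt\lesssim\varepsilon^{1-s}$.*

*Proof.* If $\theta\ge2$, then $\sqrt\nu/t\le2\nu/\theta$. If $\theta\le2$, then $\sqrt\nu/t\le t^{-1}(t-t_0)^{-1/2}$, which has bounded integral. The last claim follows from $\theta\le t$. ∎

For products on a ball we use the rule
$$
H^s\cdot H^{s'}\subset L^2\qquad\text{for integers }s,s'\ge0\text{ with }s+s'\ge2. \tag{2.6}
$$
It also holds for the norms of Hilbert-valued functions.

Finally, we quote the large-data theory of the homogeneous equation $\partial_sh=Q(h,h)$.

**Theorem 2.5.** *Let $h(0)\ge0$ be smooth, nonzero and bounded by a Gaussian.*

1. *There is a global smooth solution, and its Fisher information is nonincreasing [10]. It is unique among bounded solutions of finite energy [9].*
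2. *Each moment of $h$ grows at most linearly in $s$. The entropy relative to the Maxwellian with the same mass, momentum and energy decays faster than any power of $s$. After normalization, the constants depend only on the initial entropy and moments [5].*

## 3. Local solution and basic energy estimates

We begin with the local theory. Uniformly local spaces were used for the Landau equation in [16].

**Proposition 3.1.** *Under (1.3), the problem (1.2) has a unique nonnegative local solution that is continuous in time with values in $\mathcal S$. It continues beyond any finite time up to which $\inf\rho$ stays positive and*
$$
\sup_z\sum_{|\alpha|\le4}\|\langle w\rangle^{10}\partial^\alpha f\|_{L^2(B_z\times\mathbb R^3)}
$$
*stays bounded. The same holds with $D$ replaced by $\partial_t$.*

*Proof.* In this proof the weights are centered at $0$, and $\partial^\alpha$ acts in $(y,w)$. Given $g\ge0$, consider the linear equation $D_gf=\nu\mathcal Q(g,f)$, where $D_g$ contains the field of $g$.

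Let $\beta$ decrease in time at an arbitrarily small constant rate. This produces a positive multiple of $\|\chi|w|\partial^\alpha f\|_\beta^2$. That term absorbs the factors $|w|$ coming from $\ell$, from $\nabla\chi$, and from the field acting on the weight. Both $y$ and $w$ derivatives obey the Leibniz rule for $Q$. Hence (2.1) and (2.3) give
$$
\begin{aligned}
\frac d{dt}\|\chi\partial^\alpha f\|_\beta^2+c\nu\|\chi\partial^\alpha f\|_{\beta,\sigma}^2\lesssim{}&\|\partial^\alpha f\|_{\beta,2B}^2+\|\chi\langle w\rangle^{-1}[\partial^\alpha,D_g]f\|_\beta^2\\
&+\nu\sum_{\gamma+\gamma'\le\alpha,\ \gamma'\ne\alpha}\big\|\chi\,|\partial^\gamma g|_*|\partial^{\gamma'}f|_{\beta,\sigma}\big\|^2 .
\end{aligned}\tag{3.1}
$$
With this estimate, the linear equation is solved by truncation and vanishing viscosity. The estimate of order zero, applied to the negative part, shows that $f\ge0$.

Note that $|f|_{\beta,\sigma}\lesssim|f|_\beta+|\nabla_wf|_\beta$. Sum (3.1) over $|\alpha|\le6$ and take the supremum in $z$. The iteration $g\mapsto f$ is then bounded on a short interval, and the lower bound on $\rho$ persists by the continuity equation.

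For differences of iterates, the sources are $\nu\mathcal Q(g-g',f)$ and $t^{-1}(E_g-E_{g'})\cdot\nabla_wf$. The estimate of order zero gives contraction, and also uniqueness. For higher orders and larger $\beta<\beta_*$, (3.1) is linear in the highest norms. These norms are therefore bounded on the same interval.

For continuation, take $g=f$. We use induction first on the number of $w$ derivatives and then on the number of $y$ derivatives, lowering $\beta$ slightly at each step.

By (2.6), the last sum in (3.1) is controlled by the hypothesis and by previous steps, except possibly for the term $\gamma=\alpha$. That term is controlled by the hypothesis if $\partial^\alpha$ is a pure $y$ derivative of order at most four. Otherwise it is handled by Gronwall's inequality, since $\nu\sup_{2B}|f|^2_{\beta,\sigma}$ is then already known to be integrable in time.

The transport commutator contains only earlier terms. By Lemma 2.3, the field commutator is bounded by earlier dissipation terms. ∎

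Next let $h$ solve $\partial_th=\nu\mathcal Q(h,h)$ with $h(t_0)=f_0$. Its Maxwellian is $M_0$ for all times. Put $G^h=h-M_0$.

**Proposition 3.2.** *The solution $h$ is global. For every $\alpha$, every $p\ge0$ and every $\beta\in(1/(4T_1),\beta_*)$, with weights centered at $u_0$,*
$$
\sup_y\Big(\sup_t\theta^p|\partial^\alpha G^h|_\beta^2+\int_{t_0}^\infty\nu\theta^p|\partial^\alpha G^h|_{\beta,\sigma}^2\,dt\Big)\le C_{\alpha,p,\beta}.
$$

*Proof.* For fixed $y$, the sum $h_1$ solves the homogeneous Landau equation in the time $s=\theta-1$. Its initial Fisher information is bounded uniformly in $y$, because a nonnegative function satisfies
$$
|\nabla h_1|^2\lesssim h_1\Big(h_1+\sup_{|w'-w|\le1}|\nabla^2h_1(w')|\Big).
$$
By Theorem 2.5 and Sobolev's inequality, $h_1$ stays bounded in $L^3$. By the Csiszár–Kullback inequality, $G_1^h$ decays in $L^1$ faster than any power. Interpolation with the moments gives $|G_1^h|_*\lesssim\theta^{-p}$ for every $p$.

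We argue by induction on $|\alpha|$. The function $g=\partial^\alpha G^h$ satisfies $Pg=0$ and
$$
\partial_tg=\nu\mathcal Q(h,g)+\nu\mathcal Q(g,M_0)+\nu\mathbf 1_{\alpha\ne0}\mathcal Q(g,G^h)+R .
$$
Each term of $R$ contains a derivative of $G^h$ of lower order. On a bounded interval of $s$, the claim follows from (2.1), (2.3) and Gronwall's inequality.

For large $s$, $|G_1^h|_*$ is small. Put $X=C|g|_{M_0}^2+|g|_\beta^2$ with $C$ large. Lemma 2.2, (2.1) and (2.2) give
$$
X'+c\nu|g|_{\beta,\sigma}^2\lesssim\nu\mathbf 1_{\alpha\ne0}|G^h|_{\beta,\sigma}^2X+\nu\sum_{|\gamma|<|\alpha|}|\partial^\gamma G^h|_{\beta,\sigma}^2 .
$$
This proves the claim for $p=0$. Multiplication by $\theta^p$ adds the term $p\nu\theta^{p-1}X\lesssim\nu\theta^{p-1}|g|^2_{\beta',\sigma}$, for any $\beta'\in(\beta,\beta_*)$. Induction on $p$, as in [20], completes the estimate. Proposition 3.1 then gives global existence. ∎

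We now set up the a priori estimates for (1.2). Fix numbers
$$
\frac1{4T_1}<\bar\beta_4<\dots<\bar\beta_0<\beta_*,\qquad\text{and put}\quad \beta_j=\bar\beta_j+t^{-1/4},\quad r_j=\frac14-\frac j{100}.
$$
In estimates localized at $z$, we write $\n u$ and $\theta$ as $\nu=\nu(z)$ and $\theta=\theta(t,z)$. Suppose that on $[t_0,t_1]$, for all $z$ and with $j=|\alpha|$,
$$
\|\rho_\pm-\rho_{0,\pm}\|_{H^3(B)}\le\varepsilon^{1/4},\quad \|T-T_0\|_{H^3(B)}\le\varepsilon^{1/8},\quad \|u-u_0\|_{H^3(B)}\le\varepsilon^{1/8}\log(e\theta), \tag{H1}
$$
$$
\theta^{2r_j}\|\chi\partial^\alpha G\|_M^2+\int_{t_0}^t\nu\theta^{2r_j}\|\chi\partial^\alpha G\|_{M,\sigma}^2\le A\qquad(j\le3), \tag{H2}
$$
$$
\|\chi\partial^\alpha f\|_M^2\le A\theta^{6/5}\qquad(j=4), \tag{H3}
$$
$$
\|\chi\partial^\alpha f\|_{\beta_j}^2+\int_{t_0}^t\nu\|\chi\partial^\alpha f\|_{\beta_j,\sigma}^2\le A\theta^{3+2j}\qquad(j\le4). \tag{H4}
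$$
At points within distance $4$ of each other, the values of $\nu$ and of $\theta$ are comparable, with an absolute constant $C_*$. The bounds above therefore hold on $2B$ without the cutoff, up to constants.

We choose first $A$, then a large number $K$, and finally $\varepsilon_0$. The letter $\kappa$ denotes an arbitrarily small positive number that may change from line to line. Implicit constants may depend on $A$ and $\kappa$; they depend on $K$ only in $\lesssim_K$. The constants $c$, $A_0$ and $C_0$ depend only on the data bounds.

Fix a large $N$. For $k\le3$, set
$$
e_k=\sum_{|\alpha|\le k}\|\langle\xi\rangle^NM^{-1/2}\partial^\alpha G\|_{H^{k-|\alpha|}(2B;L^2_w)} .
$$
Define $d_k\ge e_k$ in the same way with $H^1_w$ in place of $L^2_w$. Also put
$$
s_k[g]=\sum_{|\alpha|\le k}\|\partial^\alpha g\|_{\beta_{|\alpha|},\sigma,2B},\qquad d_{-1}=s_{-1}=0 .
$$

**Lemma 3.3.** *Under (H1)–(H4),*
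$$
e_k\lesssim\theta^{-r_k+\kappa},\qquad \int_{t_0}^t\nu\theta^{2r_k-\kappa}d_k^2\lesssim1,\qquad \|\langle\xi\rangle^N\partial^4f\|_{M,2B}\lesssim\theta^{3/5+\kappa}. \tag{3.2}
$$
*With $M$ in place of $G$, the quantities $e_3$ and $d_3$ are $O(\theta^\kappa)$. Furthermore,*
$$
\|E\|_{H^4(2B)}\lesssim\varepsilon^{1/4}\sqrt\nu,\qquad \|\mathcal R\|_{H^3(2B)}\lesssim\theta^{3/5+\kappa},\qquad |\partial_tU|\lesssim\varepsilon^{1/4}\frac{\sqrt\nu}t+\frac{\theta^\kappa}{t^2}. \tag{3.3}
$$
*For $|\gamma|<j$ and any $g$,*
$$
\|e^{\beta_j|\xi|^2}\partial^\gamma g\|_{H^{j-1-|\gamma|}(2B;H^1_w)}\lesssim\theta^\kappa s_{j-1}[g]. \tag{3.4}
$$

*Proof.* A $y$ derivative of $M$, or of a weight, produces a polynomial in $\xi$ multiplied by derivatives of $U$. By (H1), $U$ is $O(\log(e\theta))$ in $H^3$. Leibniz's rule and (2.6) therefore remove the $y$ derivatives from the weights, at the cost of a factor $\theta^\kappa$ and a polynomial in $\xi$. This gives the assertion about $M$. It also gives (3.4), since the gaps between the $\beta_j$ absorb the polynomial.

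For (3.2) we use
$$
\langle\xi\rangle^{N'}\lesssim\theta^\kappa+\theta^{-100}e^{c|\xi|^2},\qquad 0<c<\bar\beta_4-\frac1{4T}.
$$
The first part is controlled by (H2)–(H3), and the second by (H4). The same splitting applies to the $w$ gradient.

The bound on $E$ follows from Lemma 2.3 and (H1). The bounds on $\mathcal R$ and $\partial_tU$ follow from (1.6) and (3.2). For the last one, note that $\nabla_yf$ is $O(\theta^\kappa)$ in $H^2\subset L^\infty$. ∎

The stronger weights are compatible with transport and with the field.

**Lemma 3.4.** *For $j\le4$ and any $g$,*
$$
\frac d{dt}\|\chi g\|_{\beta_j}^2\le2(Dg,\chi^2e^{2\beta_j|\xi|^2}g)+C\varepsilon^{1/4}\nu\|\chi g\|_{\beta_j,\sigma}^2+Ct^{-5/4}\|g\|_{\beta_j,2B}^2 .
$$

*Proof.* Integrate by parts in $y$ and $w$. The time derivative of $\beta_j$ contributes the factor $-\frac12t^{-5/4}|\xi|^2\chi^2$.

By (3.3) and $|\nabla u|+|u|\lesssim\theta^\kappa$, the other derivatives of the weight and the term $w\cdot\ell$ contribute at most
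$$
C\varepsilon^{1/4}t^{-1}\sqrt\nu\,\langle\xi\rangle\chi^2+Ct^{-2}\theta^\kappa\big(\langle\xi\rangle^2\chi^2+\mathbf 1_{2B}\big).
$$
Young's inequality gives $t^{-1}\sqrt\nu\langle\xi\rangle\le\nu\langle\xi\rangle^{-1}+t^{-3/2}\langle\xi\rangle^2$. Since $t\ge1/\varepsilon$, the negative term absorbs all the terms quadratic in $\xi$. ∎

Let $\tau=\tau_z$ be the time at which $\theta=K$. Before this time, $f$ stays close to $h$.

**Lemma 3.5.** *If $\varepsilon_0$ is small, then for $t\le\min(\tau,t_1)$ the bounds (H2)–(H4) hold with a constant $A_0$ in place of $A$. This constant is independent of $A$ and $K$.*

*Proof.* The difference $q=f-h$ vanishes at $t_0$ and satisfies
$$
Dq=\nu\mathcal Q(f,q)+\nu\mathcal Q(q,h)-(D-\partial_t)h .
$$
At order $j=|\alpha|\le4$ we work in the range $\theta\le C_*^{5-j}K$. There $\int\nu\,dt\lesssim_K1$ and $|u|\lesssim_K1$. By (H4) and Proposition 3.2, the energies of $f$, $h$ and $q$ are also $\lesssim_K1$.

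Let
$$
k(t)=\sup_{2B}\sum_{|\gamma|\le4}\big|e^{\beta_0|\xi|^2}\partial^\gamma h\big|_{H^1_w}.
$$
Proposition 3.2 and Sobolev's inequality give $\int\nu k^2\,dt\lesssim_K1$.

Put $X=\|\chi\partial^\alpha q\|_{\beta_j}^2$, and let $X_<$ be the sum of the lower-order energies of $q$ on $2B$. Apply Lemma 3.4. Use (2.3) for $\mathcal Q(f,\partial^\alpha q)$, and use (2.1), (2.6) and (3.4) for the other collision terms. This gives
$$
X'+c_K\nu\|\chi\partial^\alpha q\|_{\beta_j,\sigma}^2\lesssim_K\nu(1+k^2)(X+X_<)+\nu s_{j-1}[q]^2+\varepsilon^{1/2}\nu k^2+t^{-5/4}.
$$
Here the field part of the source was estimated by
$$
\varepsilon^{1/4}t^{-1}\sqrt\nu\,kX^{1/2}\le\varepsilon^{1/2}\nu k^2+t^{-2}X .
$$
The field commutator was treated in the same way. By Gronwall's inequality and induction on $j$, the energies and integrated dissipations of $q$ are $\lesssim_K\varepsilon^{1/4}$.

It follows that $U-U_0$ is $\lesssim_K\varepsilon^{1/8}$ in $H^4(2B)$. The same then holds for $M-M_0$ in the norms of (H4).

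Now $G=G^h+q+M_0-M$, and the norms with weight $M^{-1/2}$ are bounded by those with weight $e^{\beta_4|\xi|^2}$. Since $|u-u_0|\le1$ for small $\varepsilon_0$, Proposition 3.2 gives the result. ∎

After time $\tau$, we estimate the top derivatives in the norm of the local Maxwellian. In this norm, transport loses no derivative and the collision operator has a sign.

**Lemma 3.6.** *For $|\alpha|=4$ and $t\ge\tau$, we have $\|\chi\partial^\alpha f\|_M^2\le(A_0+1)\theta^{6/5}$.*

*Proof.* Put $g=\partial^\alpha f$ and $g^\perp=g-Pg$. Then
$$
Dg=\nu\mathcal Lg+\nu\big(\mathcal Q(G,g)+\mathcal Q(g,G)\big)+R-[\partial^\alpha,D]f,
$$
where $R$ contains the collision terms with at most three derivatives on each factor. Take the $M$ inner product with $\chi^2g$. By (2.5), all the collision terms pair only with $g^\perp$.

Lemma 2.2 gives the dissipation $c\nu\|\chi g^\perp\|_{M,\sigma}^2$. We have $|g|_{M,\sigma}\lesssim|g^\perp|_{M,\sigma}+|g|_M$ and $\sup_{2B}|G|_M\lesssim K^{-1/5}$. By (2.1), the terms containing $G$ are therefore absorbed, up to $C\nu d_2^2\|\chi g\|_M^2$. By (2.1) and (2.6), the contribution of $R$ is absorbed up to $C\nu\theta^\kappa(1+d_3^2)$.

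The commutator contributes at most
$$
C\theta^\kappa\big(t^{-2}+t^{-1}\sqrt\nu(1+d_3)\big)\|\chi g\|_M\lesssim\nu\theta^\kappa(1+d_3^2)+t^{-2}\theta^{6/5+\kappa}.
$$

It remains to consider the derivatives that fall on $\chi^2/M_\pm$, together with the term $w\cdot\ell$. By (3.3) they are bounded by
$$
CM_\pm^{-1}\big(\varepsilon^{1/4}t^{-1}\sqrt\nu\,\chi^2\langle\xi\rangle^2+t^{-2}\theta^\kappa\langle\xi\rangle^3\mathbf 1_{2B}\big).
$$
By (3.2), the second part contributes $O(t^{-2}\theta^{6/5+\kappa})$. For the first part, split one factor $g$ as $Pg+g^\perp$:
$$
|\langle\xi\rangle g|_M^2\lesssim|g|_M^2+|\langle\xi\rangle^{5/2}g|_M\,|g^\perp|_{M,\sigma}.
$$
Cauchy's inequality absorbs the last product, again up to $O(t^{-2}\theta^{6/5+\kappa})$. Altogether,
$$
\frac d{dt}\|\chi g\|_M^2\lesssim\nu\theta^\kappa(1+d_3^2)+\big(\nu d_2^2+\varepsilon^{1/4}t^{-1}\sqrt\nu+t^{-2}\theta^\kappa\big)\theta^{6/5}.
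$$
By (3.2), $\int_\tau^t\nu d_2^2\lesssim K^{-1/4}$. With Lemma 2.4, the integral of the right side from $\tau$ is at most
$$
C\theta^{1+\kappa}+C(K^{-1/4}+\varepsilon^{1/4})\theta^{6/5}.
$$
This is at most $\theta^{6/5}$ for large $K$ and small $\varepsilon_0$. Lemma 3.5 bounds the value at $\tau$. ∎

**Lemma 3.7.** *For $t\ge\tau$, (H4) holds with $C_0A_0+1$ in place of $A$.*

*Proof.* Let $g=\partial^\alpha f$ and $j=|\alpha|$, and apply Lemma 3.4. In the principal term write $\mathcal Q(f,g)=\mathcal Q(M,g)+\mathcal Q(G,g)$. By (2.2), (2.1) and the smallness of $G$, this gives the dissipation, with an error $C\nu\|g\|_{M,2B}^2\lesssim\nu\theta^{6/5}$.

Every other collision term has the form $\partial^{\gamma''}\nu\,\mathcal Q(\partial^\gamma f,\partial^{\gamma'}f)$ with $|\gamma'|<j$. Lemma 3.3 and (2.6) give
$$
\big\||\partial^\gamma f|_*|\partial^{\gamma'}f|_{\beta_j,\sigma}\big\|_{L^2(2B)}\lesssim\theta^{3/5+\kappa}s_{j-1}[f].
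$$
Also,
$$
\|[\partial^\alpha,D]f\|_{\beta_j,2B}\lesssim\theta^\kappa\big(t^{-2}\theta^{j+1/2}+t^{-1}\sqrt\nu\,s_{j-1}[f]\big).
$$
Consequently
$$
\frac d{dt}\|\chi g\|_{\beta_j}^2+c\nu\|\chi g\|_{\beta_j,\sigma}^2\lesssim\nu\theta^{6/5}+\nu\theta^{6/5+\kappa}s_{j-1}[f]^2+t^{-5/4}\theta^{3+2j}.
$$
By (H4) at lower order, the integral of the right side is at most $C(\theta^{-4/5+\kappa}+\varepsilon^{1/4})\theta^{3+2j}$. Since $\theta\ge K$, the lemma follows from Lemma 3.5. ∎

## 4. Time decay and global solution

We now prove that $G$ decays. By Lemma 2.2, the dissipation controls the whole weighted difference $f_2$, and in particular the current.

**Lemma 4.1.** *For $t\ge\tau$, (H2) holds with $C_0A_0+1$ in place of $A$.*

*Proof.* Since $\partial_tM=P\partial_tf$,
$$
\partial_tG=\nu\mathcal LG+\nu\mathcal Q(G,G)-t^{-2}S_1-t^{-1}S_2,
$$
$$
S_1=(I-P)\big(w\cdot(\nabla_y+\ell)f\big),\qquad S_2=(I-P)(\pm E\cdot\nabla_wf).
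$$
Apply $\partial^\alpha$ with $j=|\alpha|\le3$, and take the $M$ inner product with $\theta^{2r_j}\chi^2\partial^\alpha G$. Since $P\partial^\alpha G=0$, Lemma 2.2 gives the full dissipation $c\nu\theta^{2r_j}\|\chi\partial^\alpha G\|_{M,\sigma}^2$.

*Collision terms.* The commutator $[\partial^\alpha,\nu\mathcal L]G$ contains at most $j-1$ derivatives of $G$. By (2.1), (2.6) and Lemma 3.3, this commutator and the quadratic term are absorbed up to
$$
C\nu\theta^{2r_j+\kappa}\big(d_{j-1}^2+e_3^2d_j^2\big).
$$
Here $\theta^\kappa e_3^2\lesssim\theta^{-1/4}$. Differentiating the time weight gives at most $C\nu\theta^{2r_j-1}d_j^2$.

*Transport.* By (3.2), $\|\partial^\alpha S_1\|_{M,2B}\lesssim\theta^{3/5+\kappa}$. Its contribution is at most
$$
Ct^{-2}\theta^{2r_j+3/5+\kappa}e_j\lesssim t^{-2}\theta^{9/10}.
$$

*Field.* By (3.3), $\|\partial^\alpha S_2\|_{M,2B}\lesssim\sqrt\nu\,\theta^\kappa(1+d_j)$. Since $e_j\le d_j$ and $e_j\lesssim1$, its contribution is at most
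$$
C\theta^{2r_j+\kappa}t^{-1}\sqrt\nu\,d_j\lesssim\nu\theta^{2r_j-1/4}d_j^2+t^{-2}\theta^{9/10}.
$$

*Weight.* We have $|\partial_t\log M|\lesssim|\partial_tU|\langle\xi\rangle^2$. By (3.3), the time derivative of $1/M$ contributes at most
$$
C\theta^{2r_j}\big(t^{-1}\sqrt\nu+t^{-2}\theta^\kappa\big)e_j^2,
$$
which obeys the same bound as the field term.

We conclude that
$$
\frac d{dt}\big(\theta^{2r_j}\|\chi\partial^\alpha G\|_M^2\big)+c\nu\theta^{2r_j}\|\chi\partial^\alpha G\|_{M,\sigma}^2\lesssim\nu\theta^{2r_j+\kappa}d_{j-1}^2+\nu\theta^{2r_j-1/4}d_j^2+t^{-2}\theta^{9/10}.
$$
Recall that $2r_j=2r_{j-1}-1/50$ and that $\theta\ge K$. By (3.2) and Lemma 2.4, the integral of the right side from $\tau$ is $O(K^{-1/100}+\varepsilon^{1/10})$. Lemma 3.5 controls the interval $[t_0,\tau]$. ∎

The decay of the current now controls the temperature.

**Lemma 4.2.** *If $\varepsilon_0$ is small, then (H1) holds with its right sides halved.*

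*Proof.* Both Maxwellians have mean velocity $u$, and $\int G_\pm=0$. Hence $J=\int w(G_+-G_-)\,dw$, and
$$
\|J\|_{H^3(B)}\lesssim e_3\lesssim\theta^{-1/5}. \tag{4.1}
$$
From (1.6), (3.3) and (4.1), in the norm of $H^3(B)$,
$$
\|\partial_t\rho_\pm\|\lesssim t^{-2}\theta^{2/3},\qquad \|\partial_tT\|\lesssim\varepsilon^{1/4}\frac{\sqrt\nu}t\theta^{-1/5}+t^{-2}\theta^{2/3},\qquad \|\partial_tu\|\lesssim\varepsilon^{1/4}\frac{\sqrt\nu}t+t^{-2}\theta^{2/3}.
$$
By Lemma 2.4, the three time integrals are $O(\varepsilon^{1/3})$, $O(\varepsilon^{1/4})$ and $O(\varepsilon^{1/4}\log(e\theta))$, respectively. ∎

*Proof of Theorem 1.1.* Take $C_0\ge1$ and $A=2(C_0A_0+1)$. Then choose $K$ large and $\varepsilon_0$ small, as required above.

The bounds (H1)–(H4) hold with a margin at $t_0$. The solution of Proposition 3.1 is continuous in $\mathcal S$, so the normalized quantities in these bounds are continuous in time, uniformly in $z$. Lemmas 3.5–3.7, 4.1 and 4.2 improve every bound by a factor of two. Hence (H1)–(H4) hold on the whole interval of existence.

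On bounded time intervals, (H1) and (H4) verify the continuation criterion of Proposition 3.1. The solution is therefore global. The estimates (1.5) follow from (H1), Lemma 3.3 and $H^2\subset L^\infty$.

Finally, $dx\,dv=dy\,dw$ and $v=y+w/t$. Since $\langle y\rangle^2\nu$ is integrable and $|E|\lesssim\sqrt\nu$, the mass and the energy are finite. ∎

## 5. Further asymptotics

*Proof of Theorem 1.2.* By Lemma 3.3, the function $|\langle\xi\rangle^N\nabla_yf|_M+|\langle\xi\rangle^Nf|_M$ is $O(\theta^\kappa)$ pointwise in $y$. Hence $|\mathcal R|\lesssim\theta^\kappa\le t^\kappa$.

*Densities and field.* Equation (1.6) gives $|\partial_t\rho_\pm|\lesssim t^{-2+\kappa}$. So $\rho_\pm$ converges uniformly, at the rate $t^{-1+\kappa}$. Let $E^\infty=-\nabla(-\Delta)^{-1}(\nu\varrho^\infty)$. By Lemma 2.3, $|E-E^\infty|\lesssim t^{-1+\kappa}$.

*Mean velocity.* It follows that
$$
\partial_tu=\frac1t\,\frac{\varrho^\infty E^\infty}{\rho^\infty}+O(t^{-2+\kappa}).
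$$
Integrating this defines $u^\infty$. It gives the stated expansion of $u$, together with $|u^\infty-u_0|\lesssim t_0^{-1/2}\le\varepsilon^{1/2}$.

*Temperature.* By (4.1),
$$
|\partial_tT|\lesssim t^{-1}\sqrt\nu\,\theta^{-1/5}+t^{-2+\kappa}.
$$
By Lemma 2.4 and $\theta\le t$, the temperature has a limit $T^\infty$, and $|T-T^\infty|\lesssim\theta^{-1/5}$.

The bounds on $\rho_\pm^\infty-\rho_{0,\pm}$ and $T^\infty-T_0$ follow from (H1). ∎
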